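# Sparsity Is Not Enough: A Superpolynomial Barrier for Learning Markov Neighborhoods

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a Gaussian Markov network with $p$ vertices, maximum degree $d$, and nonzero partial correlations bounded away from zero. Exhaustive search recovers it from $O(d\log p)$ samples, after which Markov neighborhood regression gives confidence intervals of length $O(n^{-1/2})$. It has been open whether a polynomial-time algorithm can recover the network from $(d\log p)^{O(1)}$ samples. The best published lower bound is quadratic in $d$.

This paper raises the exponent from two to an arbitrary constant. For every $C$, we construct networks whose nonzero partial correlations all have magnitude at least $1/10$, and for which $d^C$ samples do not suffice to decide efficiently whether one given vertex has any neighbor. The bound is unconditional for polynomial tests of degree up to order $d^{1/3}$. It extends to all polynomial-time algorithms under a conjecture about a discrete planted labeling problem. Under the same conjecture, every polynomial-time confidence interval for a regression coefficient must have constant length, even when the sparsity is an arbitrarily small power of the sample size.

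## 1 Introduction

Regression with many more features than samples is now routine, and much recent work seeks confidence intervals and $p$-values in this setting. The desparsified Lasso (Zhang and Zhang, 2014; van de Geer et al., 2014; Javanmard and Montanari, 2014) gives intervals of length $O(n^{-1/2})$ for sparse models with well-conditioned designs. Cai and Guo (2017) studied the minimax length for such designs.

Markov neighborhood regression (MNR), proposed by Liang, Xue and Jia (2020), takes another route. It estimates the set of true features and the Markov blanket of the target feature, and then runs least squares on their union. Its authors argue that sparsity of these two structures is all that the method essentially needs, while noting that their technical conditions exclude strong collinearity.

If computation is ignored and the edges are not too weak, that argument is right. Misra, Vuffray and Lokhov (2020) showed that a Gaussian network of degree $d$, with nonzero partial correlations of magnitude at least $\kappa$, can be recovered from $O(\kappa^{-2}d\log p)$ samples. They need no condition on the eigenvalues, but their algorithm takes time $p^{O(d)}$.

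The known polynomial-time methods assume more. Nodewise regression (Meinshausen and Bühlmann, 2006) and its relatives need eigenvalue or incoherence conditions. Kelner et al. (2020) removed these conditions for attractive and walk-summable networks. For general networks it has remained open whether polynomial time and $(d\log p/\kappa)^{O(1)}$ samples suffice.

The published lower bounds leave room for a positive answer. Kelner et al. (2024) and Buhai, Ding and Tiegel (2024) derived a quadratic barrier for sparse regression from a conjecture on negatively spiked sparse PCA, which they supported by low-degree calculations. The former paper also obtained a lower bound of order $d^{2-\epsilon}$ for learning networks with constant $\kappa$. A quadratic barrier is compatible with the condition $d=o(\sqrt n)$ used by MNR. Other hardness results require the estimator to be sparse (Zhang, Wainwright and Jordan, 2014; Gupte, Vafa and Vaikuntanathan, 2024), or concern general linear functionals at moderate sparsity (Xie and Huang, 2026).

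This paper shows that no polynomial in $d$ and $\log p$ suffices. We construct two families of regression models, each with a sparse network and only strong edges. In the first, $X_1$ is isolated among the features and $\beta_1$ is close to one. In the second, $X_1$ has about $d$ neighbors and $\beta_1=0$. With $d^C$ samples, we prove the following.

- Low-degree polynomials cannot separate the two families. This statement is unconditional.
- A polynomial-time algorithm that distinguishes them would solve a planted labeling problem that we conjecture to be hard.
- Under that conjecture, efficient Markov blanket estimation and efficient nontrivial inference for $\beta_1$ are both impossible.

The construction uses several older ideas. The labeling problem is a layered form of planted label cover (Chlamtáč et al., 2017), with parameters guided by the log-density method of Bhaskara et al. (2010). We hide an index by evaluating a polynomial along a random line, as in instance hiding and private information retrieval (Beaver and Feigenbaum, 1990; Chor et al., 1998). Repeating this step hides a long vector in a short sum of features.

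Strong edges cause a further difficulty. They force $X_1$ to contain the private noise of its neighbors, and the reduction must generate $X_1$ without knowing those neighbors. We solve this by making the hidden vector cancel their noise on the observed sample. The device resembles key-dependent messages in cryptography (Black, Rogaway and Shrimpton, 2002).

Section 2 gives the construction and the reduction. Section 3 derives the lower bounds, and Section 4 discusses their scope. All proofs are in the Appendix.

## 2 Hiding a Markov Neighborhood

### 2.1 Linear Regression on a Sparse Network

Consider $n$ independent samples from
$$
Y=X_1\beta_1+\cdots+X_p\beta_p+\epsilon,\qquad X\sim N_p(0,\Theta^{-1}),\quad \epsilon\sim N(0,\sigma^2),
$$
where $\epsilon$ is independent of $X$ and $\Theta=(\theta_{ij})$. The Markov blanket of $X_j$ is $\xi_j=\{i\ne j:\theta_{ij}\ne0\}$, and any superset of $\xi_j$ is a Markov neighborhood. The set $S_*=\{j:\beta_j\neq0\}$ is the Markov blanket of $Y$ in the joint network of $(X,Y)$.

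Let $\mathcal G(p,d)$ be the class of centered nonsingular Gaussian laws on $\mathbb R^p$ satisfying
$$
|\xi_j|\le d\ \text{ for all } j,\qquad
\frac{|\theta_{ij}|}{\sqrt{\theta_{ii}\theta_{jj}}}\ge\frac1{10}\ \text{ whenever }\theta_{ij}\ne0 .
$$
Let $\mathcal M(p,d)$ be the class of regression models in which $X$ has a law in $\mathcal G(p,d)$, $(X,Y)$ has a law in $\mathcal G(p+1,d)$, and $\sigma^2\theta_{11}\le1$. Inference over this class is statistically easy.

**Lemma 1.** *Suppose that $p\to\infty$ and $d\log p=o(n)$. If MNR uses the algorithm of Misra, Vuffray and Lokhov (2020) to estimate $\xi_1$ and $S_*$, then its interval for $\beta_1$ has coverage $1-\alpha+o(1)$ and length $O_P(n^{-1/2})$, uniformly over $\mathcal M(p,d)$.*

### 2.2 A Planted Labeling Problem

Fix an integer $c\ge16$. All limits are taken as an integer $b\to\infty$, all statements are for sufficiently large $b$, and implied constants may depend on $c$. Set
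$$
k=b^{12},\quad d=k+2,\quad n=b^c,\quad H=4c,\quad r=b^H=n^4,\quad g=b^2,\quad Q=b^{H+16}.
$$
Thus $n\asymp d^{c/12}$, with an arbitrarily large exponent.

Let $\mathcal P_1,\ldots,\mathcal P_{H+1}$ be disjoint sets of *positions*, with $|\mathcal P_l|=kb^{l-1}$. We identify $\mathcal P_{H+1}$ with $\{1,\ldots,r\}\times\mathcal P_1$. Put $t_{H+1}=2H$ and $t_l=10(H+16)t_{l+1}$. Define the *labels* and *symbols* of layer $l$ by
$$
\mathcal L_l=\{0,\ldots,b-1\}^{t_l},\qquad \mathcal Q_l=\{0,\ldots,Q-1\}^{t_{l+1}}.
$$
For $l\le H$ we have $|\mathcal L_l|=|\mathcal Q_l|^{10}$. All these sets have size polynomial in $b$.

A *template* consists of two kinds of public data:

- for each $l\le H$ and $\gamma\in\mathcal P_{l+1}$, a list of distinct *members* $a(\gamma,0),\ldots,a(\gamma,g-1)\in\mathcal P_l$;
- for each $(i,a)\in\mathcal P_{H+1}$, a map $f_{i,a}:\mathcal L_1\to\mathcal L_{H+1}$.

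Write $|\gamma\cap R|$ for the number of members of $\gamma$ in a set $R$. The template is *admissible* if
$$
e(R):=\sum_{\gamma\in\mathcal P_{l+1}}(|\gamma\cap R|-1)_+\le8|R|
\quad\text{for all } l\le H \text{ and } R\subseteq\mathcal P_l \text{ with } |R|\le b^4. \tag{1}
$$

An instance consists of tables $T_{\gamma,s}:\mathcal L_l\to\mathcal Q_l$, for $l\le H$, $\gamma\in\mathcal P_{l+1}$ and $0\le s<g$. Under the null law $\mathsf T_0$, all entries are independent and uniform. The planted law $\mathsf T_1$ starts from null tables and modifies them in two steps.

1. Draw independent uniform labels $z_a\in\mathcal L_l$ for $a\in\mathcal P_l$ and $l\le H$. In the last layer, set $z_{(i,a)}=f_{i,a}(z_a)$.
2. For each $l\le H$ and $\gamma\in\mathcal P_{l+1}$, independently draw $v_\gamma$ uniformly from $\{0,\ldots,Q-b^3\}^{t_{l+1}}$, and overwrite
$$
T_{\gamma,s}(z_{a(\gamma,s)})=v_\gamma+s\,z_\gamma,\qquad s=0,\ldots,g-1. \tag{2}
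$$

The planted entries for $\gamma$ therefore form an arithmetic progression whose difference is the label of $\gamma$.

The *column* $(a,z)$ is the collection of entries $T_{\gamma,s}(z)$ with $a(\gamma,s)=a$. A function of the tables has *degree at most $D$* if it is a sum of functions that each depend on at most $D$ columns. This includes every polynomial of degree $D$ in the indicators of the entries.

**Lemma 2.** *(i) Member lists satisfying (1) exist.*

*(ii) For every admissible template and every function $F$ of degree at most $b^4$,*
$$
|E_{\mathsf T_1}F-E_{\mathsf T_0}F|\le2Q^{-1/2}\,\mathrm{sd}_{\mathsf T_0}(F).
$$

The low-degree heuristic (Hopkins, 2018; Kunisky, Wein and Bandeira, 2022) then predicts that distinguishing the two laws takes time $\exp(b^{4-o(1)})$. We conjecture somewhat less.

**Conjecture 1.** *For each $c$ and each sequence of admissible templates, circuits of size $2^{O(b^3)}$ distinguish $\mathsf T_0$ from $\mathsf T_1$ with advantage $o(1)$.*

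**Remark 1.** A single layer is essentially a planted label cover problem in which every small set of positions has many consistent labelings by chance. The linking of the layers, and the feedback from the first layer to the last through $f_{i,a}$, are specific to this paper. Theorem 1 and Theorem 2(i) below do not use the conjecture.

### 2.3 From Tables to a Markov Network

We first turn the tables into vectors. Let $\mathrm{val}$ be a bijection from $\mathcal L_{H+1}$ onto the grid $\{-b+2ub^{1-2H}:0\le u<b^{2H}\}$. Write $[x]$ for the label of a grid point nearest to $x$. For $l\le H$, $t=t_{l+1}$, $m\in\mathcal L_{l+1}$ and $q\in\mathcal Q_l$, define
$$
\psi_{s,m}(q)=\frac{(-1)^{g-1-s}}{s!\,(g-1-s)!}\;s^{\,g-1-t(b-1)}\prod_{i=1}^t\ \prod_{\substack{0\le u<b\\u\ne m_i}}\frac{q_i-us}{m_i-u}.
$$
Let $e_1,\ldots,e_r$ be the standard basis of $\mathbb R^r$. Start with $w_{(i,a),m}=\mathrm{val}(m)e_i$ in the last layer. For $l=H,\ldots,1$, $a\in\mathcal P_l$ and $z\in\mathcal L_l$, set
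$$
w_{a,z}=\sum_{(\gamma,s):\,a(\gamma,s)=a}\ \sum_{m\in\mathcal L_{l+1}}\psi_{s,m}\big(T_{\gamma,s}(z)\big)\,w_{\gamma,m}. \tag{3}
$$

**Lemma 3.** *The vectors $w_{a,z}$ are computable in polynomial time and satisfy $\|w_{a,z}\|_\infty\le2^{b^3}$. Their coordinates have degree at most $H$ as functions of the tables. Whenever (2) holds,*
$$
\sum_{a\in\mathcal P_1}w_{a,z_a}=\sum_{a\in\mathcal P_1}\sum_{i=1}^r\mathrm{val}(z_{(i,a)})\,e_i. \tag{4}
$$

We next realize the first-layer vectors in a network of degree four. Enumerate the pairs $(a,z)\in\mathcal P_1\times\mathcal L_1$ by $j=1,\ldots,J$; we use the two indexings interchangeably. Put
$$
L=2b^3+2,\qquad \tau^2=(4^L-1)/3,\qquad \omega_{ji}=2^{b^3}(w_j)_i/\tau .
$$
Since $\tau\ge2^{L-1}$, we have $|\omega_{ji}|\le1/2$.

The *base network* is defined by the following equations, for $i\le r$ and $j\le J$. Here $U_{i,0}=V_{j,0}=0$, and each $\varepsilon$ is a new independent $N(0,1)$ variable, called an *innovation*:
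$$
\begin{aligned}
U_{i,m}&=2U_{i,m-1}+\varepsilon, && 1\le m\le L,\\
U_{i,m}&=U_{i,m-1}+\varepsilon, && L<m\le L+2J,\\
V_{j,2i-1}&=V_{j,2i-2}+(1+\omega_{ji})U_{i,L+2j-1}+\varepsilon,\\
V_{j,2i}&=V_{j,2i-1}-U_{i,L+2j}+\varepsilon,\\
V_{j,m}&=\tfrac12V_{j,m-1}+\varepsilon, && 2r<m\le2r+b^3.
\end{aligned} \tag{5}
$$
These equations amplify $r$ sources, copy them, form $J$ weighted sums, and attenuate the sums. The network has $p_0=b^{O(1)}$ vertices. Define
$$
O_j=V_{j,2r+b^3},\qquad G_i=U_{i,L}/\tau,\qquad \zeta_j=O_j-2^{-b^3}V_{j,2r}.
$$
Then $G\sim N(0,I_r)$ and $\mathrm{Var}(\zeta_j)\le4/3$. Both $G$ and $\zeta_j$ are functions of the innovations alone and do not depend on the tables.

From now on, $p=p(b)$ is any sequence with $p_0<p\le2^{b^3}$. The features are $X_1$, the base network, and $p-p_0-1$ independent standard normal variables. With two further innovations, set
$$
X_1=\eta+\varepsilon',\qquad Y=\eta+\varepsilon''. \tag{6}
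$$
In a *detached model*, $\eta\sim N(0,kr)$ is independent of everything else. In an *attached model*, $\eta=\sum_{j\in I}O_j$ for a set $I$ of size $k$.

**Lemma 4.** *(i) We have $O_j=\langle w_j,G\rangle+\zeta_j+\Delta_j$, where $|\Delta_j|\le4rJ2^{-b^3}\max|\varepsilon|$ and the maximum is over the innovations in (5).*

*(ii) Detached and attached models belong to $\mathcal M(p,d)$, and their covariance matrices have condition number $2^{O(b^3)}$.*

*(iii) In a detached model, $\xi_1=\emptyset$, $S_*=\{1\}$ and $\beta_1=kr/(kr+1)$. In an attached model, $\xi_1$ and $S_*$ both consist of the vertices $O_j$ with $j\in I$, and $\beta_1=0$.*

### 2.4 The Reduction

The following algorithm converts tables into a regression dataset without using the planted labels. It chooses the template first. Bold symbols collect the $n$ sample values of a variable. In particular, $\mathbf G$ is an $n\times r$ matrix, and $\mathbf G^+=\mathbf G^T(\mathbf G\mathbf G^T)^{-1}$.

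**Algorithm 1** (Simulation of a hidden Markov blanket)

(a) *(Random inputs)* Draw the innovations for $n$ copies of (5), the padding features, and $\boldsymbol\varepsilon',\boldsymbol\varepsilon''$. These determine $\mathbf G$ and all $\boldsymbol\zeta_{a,z}$. Given $\mathbf G$, draw independent vectors
$$
\mu_a\sim N(0,B),\quad a\in\mathcal P_1,\qquad B=I_r-\mathbf G^+\mathbf G+r\,\mathbf G^+(\mathbf G^+)^T.
$$
Repeat this step until the event $\mathcal E$ of Section A.5 holds. This event has probability $1-o(1)$.

(b) *(Template)* Use fixed member lists satisfying (1), and set
$$
f_{i,a}(z)=\big[(\mu_a-\mathbf G^+\boldsymbol\zeta_{a,z})_i\big]. \tag{7}
$$

(c) *(Base network)* Receive tables for this template. Compute (3), and evaluate (5) with the innovations from step (a).

(d) *(Target and response)* Put $\boldsymbol\eta=\mathbf G\sum_a\mu_a$, $\mathbf X_1=\boldsymbol\eta+\boldsymbol\varepsilon'$ and $\mathbf Y=\boldsymbol\eta+\boldsymbol\varepsilon''$.

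Let $\tilde P_0$ and $\tilde P_1$ be the output laws when the tables follow $\mathsf T_0$ and $\mathsf T_1$, respectively.

**Theorem 1** (Validity of Algorithm 1). *There are a prior $\pi_0$ on detached models and a prior $\pi_1$ on attached models with the following property. Let $P_i$ be the law of $n$ independent samples from a model drawn from $\pi_i$. Then, for a sequence $\epsilon_b\to0$,*
$$
\tilde P_i(A)\le(1+\epsilon_b)P_i(A)\quad\text{for every event }A\text{ and }i=0,1. \tag{8}
$$
*This also holds when the tables and the innovations of the base network are appended to the data.*

**Remark 2.** In an attached model, $\mathbf X_1$ contains the term $\sum_a\boldsymbol\zeta_{a,z_a}$, which Algorithm 1 cannot compute. By (4) and (7), the planted labels subtract this same term from the contribution of $\mathbf G$, up to rounding. What remains is the known vector $\boldsymbol\eta$. The random offsets $\mu_a$ mask the resulting dependence between the model parameters and the sample.

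## 3 Lower Bounds for Learning and Inference

### 3.1 Testing

A polynomial-time algorithm may be randomized. It runs in time $p^{O(1)}$ and reads the data rounded to $p^{O(1)}$ bits.

**Theorem 2.** *(i) Uniformly over polynomials $F$ of degree at most $b^4/H$ in the $n(p+1)$ entries of the dataset,*
$$
|E_{P_1}F-E_{P_0}F|\le o(1)\,\big\{\mathrm{sd}_{P_0}(F)+\mathrm{sd}_{P_1}(F)\big\}. \tag{9}
$$
*The bound also holds for every square-integrable statistic of the appended data that has degree at most $b^4$ in the tables for each fixed value of the base innovations, the padding features, $\mathbf X_1$ and $\mathbf Y$.*

*(ii) Under Conjecture 1, every polynomial-time test $\mathcal A$ satisfies $P_1(\mathcal A=1)-P_0(\mathcal A=1)\to0$.*

**Remark 3.** Inequality (9) rules out weak separation in the sense of Bandeira et al. (2022). The degree $b^4/H$ is of order $d^{1/3}$ and grows faster than $\log p$. The second statement in (i) lets the test see the innovations directly, so the obstacle is not the large scale of the features.

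### 3.2 Markov Blanket Estimation

**Theorem 3.** *Assume Conjecture 1. Fix a positive integer $C$ and take $c=12C+4$. Suppose that an algorithm receives $d^C$ samples from an unknown law in $\mathcal G(p,d)$. No polynomial-time algorithm can perform either of the following tasks with probability at least $2/3$ for every such law and for infinitely many $b$:*

*(i) decide whether $\xi_1$ is empty;*

*(ii) output a set of at most $d^C$ vertices containing $\xi_1$.*

*In particular, no polynomial-time algorithm recovers the graph of every law in $\mathcal G(p,d)$ from $(d\log p)^{O(1)}$ samples.*

Part (ii) matters for MNR because the method needs only a Markov neighborhood and not the exact blanket.

**Remark 4.** If $p=p_0+1$, then $p$ is polynomial in $d$, and Conjecture 1 is needed only for circuits of polynomial size. If $p=2^{b^3}$, then $d=(\log_2p)^4+2$, the condition numbers are polynomial in $p$, and no polylogarithmic sample size suffices.

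### 3.3 Confidence Intervals and Causal Structure

**Theorem 4.** *Assume Conjecture 1, let $n=b^c$, and fix $\alpha\in(0,1/2)$.*

*(i) Every polynomial-time test of $\beta_1=0$ that has level $\alpha$ over $\mathcal M(p,d)$ has power at most $\alpha+o(1)$ at some detached model.*

*(ii) Every polynomial-time interval for $\beta_1$ that has coverage at least $1-\alpha$ over $\mathcal M(p,d)$ has length at least $1/2$, with probability at least $1-2\alpha-o(1)$, at some detached model.*

Here $d\log p=O(b^{15})=o(n)$, so Lemma 1 gives intervals of length $O_P(n^{-1/2})$ for the same class. Since $c$ is arbitrary, this gap occurs at sparsity below $n^\epsilon$ for every $\epsilon>0$.

The result also limits causal structure discovery. A detached model can be generated with $X_1$ as the only cause of $Y$, and their correlation tends to one. In an attached model, their association is due entirely to $k$ observed common causes. Under Conjecture 1, no efficient method can tell these explanations apart.

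## 4 Discussion

Sparsity and strong edges determine the statistical cost of learning a Gaussian network, but the results above indicate that they do not make efficient learning possible at a comparable sample size. This holds even when all but $d$ vertices have degree at most four and the graph of the base network is known. In contrast, Shen et al. (2026) gave a polynomial-time algorithm under sparsity and edge strength alone when the data are a Glauber trajectory.

There is no conflict with Theorem 1 of Liang, Xue and Jia (2020). For large $c$, our models satisfy its conditions on dimension and sparsity, but they violate its upper bound on marginal correlations. Under Conjecture 1, every efficient method needs some assumption beyond sparsity and edge strength.

The statements about all polynomial-time algorithms are conditional, and Conjecture 1 is new. Lemma 2 is evidence for it and not a proof; low-degree predictions are known to fail for some specially constructed problems (Holmgren and Wein, 2021). It would be valuable to derive the conjecture from a standard assumption. Our degree $d$ also grows with $p$, so the results do not address networks of fixed degree.

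## Appendix: Proofs

### A.1 Proof of Lemma 1

We use the following result of Misra, Vuffray and Lokhov (2020). There is an absolute constant $C_0$ such that, for a Gaussian network of degree at most $d$ whose nonzero partial correlations have magnitude at least $\kappa$, their algorithm recovers the graph with probability at least $1-\delta$ when $n\ge C_0\kappa^{-2}\{d\log p+\log(1/\delta)\}$.

Applied to $X$ and to $(X,Y)$, it recovers $D=\{1\}\cup\xi_1\cup S_*$ with probability $1-o(1)$. The $t$-interval based on the fixed set $D$ is exact, because $D\supseteq S_*$. Since $D\supseteq\xi_1$, the residual sum of squares of $\mathbf X_1$ on the other features in $D$ is distributed as $\theta_{11}^{-1}\chi^2_{n-|D|+1}$. As $|D|\le2d+1=o(n)$, the length is $O_P(\sqrt{\sigma^2\theta_{11}/n})$. ∎

### A.2 Proof of Lemma 2

(i) Choose the member lists independently and uniformly. Fix $l$, and put $K=|\mathcal P_l|\ge b^{12}$. Let $R\subseteq\mathcal P_l$ have size $u\le b^4$, and put $\rho=gu/K$ and $\lambda=K^{1/4}$. Then $P(|\gamma\cap R|\ge j)\le\rho^j$ and $\lambda\rho\le b^{-3}$. Hence
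$$
E\lambda^{(|\gamma\cap R|-1)_+}\le1+\sum_{j\ge2}\lambda^{j-1}\rho^j\le1+2\lambda\rho^2 .
$$
There are $bK$ lists, so
$$
E\lambda^{e(R)}\le\exp(2bK\lambda\rho^2)=\exp(2b^5u^2K^{-3/4})\le\exp(2u).
$$
Markov's inequality gives $P\{e(R)>8u\}\le\exp(2u)K^{-2u}$. There are at most $K^u$ sets of size $u$. Summing over $R$, $u$ and $l$ shows that (1) fails with probability $o(1)$.

(ii) Let $\ell$ be the likelihood ratio of $\mathsf T_1$ to $\mathsf T_0$, and let $\ell^z$ be the ratio conditional on all labels, so that $\ell=E_z\ell^z$. The columns are independent under $\mathsf T_0$. Every function $F$ therefore has an orthogonal Hoeffding decomposition $F=\sum_{\mathcal C}F_{\mathcal C}$ over sets $\mathcal C$ of columns. If $F$ has degree at most $b^4$, then $F_{\mathcal C}=0$ for $|\mathcal C|>b^4$. By the Cauchy–Schwarz inequality, it suffices to show that
$$
\sum_{1\le|\mathcal C|\le b^4}\|\ell_{\mathcal C}\|^2\le4/Q, \tag{10}
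$$
where the norms are in $L^2(\mathsf T_0)$.

The function $\ell^z$ depends only on the columns $(a,z_a)$. Hence $(\ell^z)_{\mathcal C}=0$ unless $\mathcal C=\{(a,z_a):a\in R\}$ for a set $R$ of positions. Suppose that this holds, and write $R_l=R\cap\mathcal P_l$.

Given $z$, the planted entries for different $\gamma$ are independent. If $\gamma\in\mathcal P_{l+1}$ has $j\ge1$ members in $R$, its $j$ entries in $\mathcal C$ are uniform on a subset of $\mathcal Q_l^{\,j}$ of size $(Q-b^3+1)^{t_{l+1}}$. Their likelihood ratio thus has squared norm
$$
|\mathcal Q_l|^{j-1}\{Q/(Q-b^3+1)\}^{t_{l+1}}.
$$
There are $O(b^{H+12})$ indices $\gamma$, so the product of the second factors is $1+O(1/b)\le2$. By (1),
$$
\|(\ell^z)_{\mathcal C}\|^2\le\|E_{\mathsf T_0}(\ell^z\mid\text{columns in }\mathcal C)\|^2\le2\prod_l|\mathcal Q_l|^{8|R_l|}.
$$

Put $N_R=\prod_l|\mathcal L_l|^{|R_l|}=\prod_l|\mathcal Q_l|^{10|R_l|}$. There are $N_R$ column sets with position set $R$, and each agrees with the random labels with probability $1/N_R$. By the triangle inequality, their total contribution to (10) is at most
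$$
N_R\cdot N_R^{-2}\cdot2\prod_l|\mathcal Q_l|^{8|R_l|}\le2Q^{-2|R|}.
$$
There are at most $Q$ positions in all. The sum in (10) is therefore at most $2\sum_{u\ge1}Q^{-u}\le4/Q$. ∎

### A.3 Proof of Lemma 3

We have $|\psi_{s,m}(q)|\le(2Q)^g$, and the sum in (3) has polynomially many terms. Each of the $H$ layers therefore increases the maximum norm by a factor of at most $\exp\{O(b^2\log b)\}$, which gives the norm bound. The coefficients in a layer are rational, with a common denominator of polynomial bit length. This gives the running time. Each application of (3) raises the degree by at most one.

For $m'\in\mathcal L_{l+1}$ and $v\in\mathbb Z^t$, consider
$$
h(s)=s^{\,g-1-t(b-1)}\prod_{i=1}^t\prod_{u\ne m_i}\frac{v_i+s(m_i'-u)}{m_i-u}.
$$
This is a polynomial in $s$ of degree at most $g-1$. Its coefficient of $s^{g-1}$ is
$$
\prod_i\prod_{u\ne m_i}\frac{m_i'-u}{m_i-u}=\mathbf 1\{m=m'\}.
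$$
That coefficient equals the $(g-1)$th finite difference of $h$ divided by $(g-1)!$. Hence
$$
\sum_{s=0}^{g-1}\psi_{s,m}(v+sm')=\mathbf 1\{m=m'\}.
$$
Combining this identity with (2) and (3) gives
$$
\sum_{a\in\mathcal P_l}w_{a,z_a}
=\sum_{\gamma\in\mathcal P_{l+1}}\sum_m\sum_s\psi_{s,m}(v_\gamma+sz_\gamma)\,w_{\gamma,m}
=\sum_{\gamma\in\mathcal P_{l+1}}w_{\gamma,z_\gamma}.
$$
Applying this for $l=1,\ldots,H$ proves (4). ∎

### A.4 Proof of Lemma 4

(i) The expression $(1+\omega_{ji})U_{i,L+2j-1}-U_{i,L+2j}$ equals $\omega_{ji}U_{i,L+2j-1}$ minus one innovation. Also, $U_{i,L+2j-1}$ equals $\tau G_i$ plus $2j-1$ innovations. Hence $V_{j,2r}$ equals $2^{b^3}\langle w_j,G\rangle$ plus a combination of innovations whose absolute coefficients sum to at most $rJ+3r\le4rJ$. Multiplying by $2^{-b^3}$ proves the claim.

(ii) and (iii). An acyclic system $Z_v=\sum_uc_{vu}Z_u+\varepsilon_v$ with standard innovations has precision matrix
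$$
\sum_v\Big(e_v-\sum_uc_{vu}e_u\Big)\Big(e_v-\sum_uc_{vu}e_u\Big)^T .
$$
The diagonal entry at $u$ is $1+\sum_vc_{vu}^2$. By inspection, this is at most $5$ in the base network and in an attached model, with or without $Y$.

Two variables occur together in at most one equation of (5). When they do, their precision entry has magnitude at least $1/2$. Each base variable has at most four neighbors arising from (5).

In an attached model, each equation of (6) adds $-1$ between its left-hand variable and each $O_j$ with $j\in I$. It also adds $+1$ between each pair of these $O_j$. No entries cancel. Thus all degrees are at most $k+2$, and all nonzero partial correlations have magnitude at least $(1/2)/5=1/10$. The statements about $\xi_1$, $S_*$ and $\beta_1$ follow, and $\sigma^2=\theta_{11}=1$.

In a detached model, $(X_1,Y)$ is independent of the other features. Its correlation and $\beta_1$ both equal $kr/(kr+1)$. Moreover, $\sigma^2\le2$ and $\theta_{11}=1/(kr+1)$.

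In both cases, the covariance matrix has trace at most $p\,2^{O(b^3)}$ and the precision matrix has trace $O(p)$. This gives the bound on the condition number. ∎

### A.5 Proof of Theorem 1

**The event $\mathcal E$.** Let $\phi_B$ be the $N(0,B)$ density, and let $\phi$ be the standard normal density in the appropriate dimension. Put
$$
W=\mathbf G\mathbf G^T/r,\qquad \Lambda_1=\prod_{a\in\mathcal P_1}\frac{\phi_B(\mu_a)}{\phi(\mu_a)}.
$$
Define $\mathcal E$ by three conditions, all of which concern step (a) only.

- (E1) $\|W-I_n\|_F\le1/2$ and $\Lambda_1\le1+1/b$.
- (E2) All base innovations and all coordinates of the $\mu_a$ have magnitude at most $b-2$.
- (E3) All the vectors $\boldsymbol\zeta_{a,z}$, $r^{-1/2}\mathbf G\mu_a$, $\boldsymbol\varepsilon'$ and $\boldsymbol\varepsilon''$ have norm at most $2\sqrt n$.

Until the last step of the proof, we consider a single draw in step (a), without conditioning on $\mathcal E$.

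We have $E\|W-I_n\|_F^2=n(n+1)/r\le2/n^2$. The matrix $B^{-1}$ has the eigenvalues $\lambda_1,\ldots,\lambda_n$ of $W$, and its other eigenvalues equal one. When $\|W-I_n\|_F\le1/2$, the Kullback–Leibler divergence satisfies
$$
\mathrm{KL}\big(N(0,I_r)^{\otimes k}\,\|\,N(0,B)^{\otimes k}\big)=\frac k2\sum_i(\lambda_i-1-\log\lambda_i)\le\frac k2\|W-I_n\|_F^2 .
$$
On this event, Pinsker's inequality gives $E(|1-\Lambda_1^{-1}|\mid\mathbf G)\le\sqrt k\,\|W-I_n\|_F$. Since $\sqrt k/n=o(1/b)$, Markov's inequality shows that (E1) has probability $1-o(1)$.

Next, $\mathbf GB\mathbf G^T=rI_n$, and $\|B\|\le2$ when $\|W-I_n\|_F\le1/2$. Conditions (E2) and (E3) now follow, with probability $1-o(1)$, from Gaussian tail bounds and a union bound over polynomially many variables. Thus $P(\mathcal E)\to1$.

**Null tables.** Let $\pi_0$ be the law of the detached model built from null tables. Under $\mathsf T_0$, the tables are independent of the draws in step (a). Given the innovations, $\boldsymbol\eta\sim N(0,krI_n)$. Hence $\boldsymbol\eta$ is independent of the innovations and the tables, and the output has exactly the law $P_0$.

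**Planted tables.** Define $\pi_1$ as follows. Draw the labels $z$ of layers $1,\ldots,H$ uniformly. Independently draw $m_a\sim N(0,I_r)$ for $a\in\mathcal P_1$, and set $z_{(i,a)}=[(m_a)_i]$. Plant these labels in null tables by (2), and call the resulting law $\mathsf T(\cdot\mid z,m)$. Finally, form the attached model with $I=\{(a,z_a):a\in\mathcal P_1\}$.

Let $\Xi$ collect the base innovations and the padding features, and put $\boldsymbol\eta^*=\sum_a\mathbf O_{a,z_a}$. Under $P_1$, the variables $(\Xi,z,m,T,\mathbf X_1,\mathbf Y)$ have joint density
$$
\phi(\Xi)\,P(z)\prod_a\phi(m_a)\ \mathsf T(T\mid z,m)\ \phi(\mathbf X_1-\boldsymbol\eta^*)\,\phi(\mathbf Y-\boldsymbol\eta^*). \tag{11}
$$

Now run Algorithm 1 with planted tables. The labels $z$ are independent of step (a). Define
$$
\delta_a=\mathbf G^+\boldsymbol\zeta_{a,z_a},\qquad m_a=\mu_a-\delta_a .
$$
By (7), the conditional law of the tables is again $\mathsf T(\cdot\mid z,m)$. The changes of variables from $\mu$ to $m$, and from $(\boldsymbol\varepsilon',\boldsymbol\varepsilon'')$ to $(\mathbf X_1,\mathbf Y)$, are translations. The same variables therefore have joint density
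$$
\phi(\Xi)\,P(z)\prod_a\phi_B(m_a+\delta_a)\ \mathsf T(T\mid z,m)\ \phi(\mathbf X_1-\boldsymbol\eta)\,\phi(\mathbf Y-\boldsymbol\eta). \tag{12}
$$
Put $\mathbf h=\boldsymbol\eta-\boldsymbol\eta^*$. The ratio of (12) to (11) is $\Lambda_1\Lambda_2\Lambda_3$, where
$$
\log\Lambda_2=\sum_a\Big(\tfrac12\|\delta_a\|^2-\langle\mu_a,\delta_a\rangle\Big),\qquad
\log\Lambda_3=\langle\boldsymbol\varepsilon'+\boldsymbol\varepsilon'',\mathbf h\rangle+\|\mathbf h\|^2 .
$$

We bound these factors on $\mathcal E$, uniformly over the labels and the planted tables. By (E1), $\|(\mathbf G\mathbf G^T)^{-1}\|\le2/r$. By (E3),
$$
\|\delta_a\|^2\le\frac{8n}r,\qquad
|\langle\mu_a,\delta_a\rangle|=\big|(\mathbf G\mu_a)^T(\mathbf G\mathbf G^T)^{-1}\boldsymbol\zeta_{a,z_a}\big|\le\frac{8n}{\sqrt r}=\frac8n .
$$
Thus $\log\Lambda_2\le12k/n=o(1)$.

By (E2), $\|m_a\|_\infty\le b-1$. Let $\bar m_a$ be $m_a$ rounded coordinatewise to the grid, so that $\|m_a-\bar m_a\|_\infty\le2b^{1-2H}$. The identity $\mathbf G\mathbf G^+=I_n$ gives the first equation below, and Lemmas 3 and 4(i) give the second:
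$$
\boldsymbol\eta=\mathbf G\sum_am_a+\sum_a\boldsymbol\zeta_{a,z_a},\qquad
\boldsymbol\eta^*=\mathbf G\sum_a\bar m_a+\sum_a\boldsymbol\zeta_{a,z_a}+\sum_a\boldsymbol\Delta_{a,z_a}.
$$
The terms $\boldsymbol\zeta_{a,z_a}$ cancel in the difference. Since $\|\mathbf G\|\le2\sqrt r$,
$$
\|\mathbf h\|\le4krb^{1-2H}+4k\sqrt n\,rJb\,2^{-b^3}\le1/n .
$$
Hence $\log\Lambda_3\le4n^{-1/2}+n^{-2}$. Together with (E1), this shows that the ratio of (12) to (11) is at most $1+o(1)$ on $\mathcal E$.

**Conditioning.** In both cases, the probability that $\mathcal E$ holds and the output lies in $A$ is at most $\{1+o(1)\}P_i(A)$. This remains true if $A$ involves $T$ and $\Xi$. Dividing by $P(\mathcal E)$ proves (8). ∎

### A.6 Proof of Theorem 2

(i) Let $\rho_i=d\tilde P_i/dP_i$. By (8), $E_{P_i}(\rho_i-1)^2=E_{\tilde P_i}\rho_i-1\le\epsilon_b$. It follows that
$$
|E_{\tilde P_i}F-E_{P_i}F|\le\sqrt{\epsilon_b}\,\mathrm{sd}_{P_i}(F),\qquad
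\mathrm{Var}_{\tilde P_0}(F)\le(1+\epsilon_b)\mathrm{Var}_{P_0}(F). \tag{13}
$$

Condition on the draws in step (a), which have the same law under $\tilde P_0$ and $\tilde P_1$. The template is then fixed and admissible, and $\Xi$, $\mathbf X_1$ and $\mathbf Y$ are fixed. By (5), each data entry is an affine function of the $\omega_{ji}$. By Lemma 3, a polynomial of degree at most $b^4/H$ in the data has degree at most $b^4$ in the tables.

Lemma 2(ii) therefore applies conditionally to both classes of statistics in the theorem. Averaging, and using Jensen's inequality and the law of total variance, gives
$$
|E_{\tilde P_1}F-E_{\tilde P_0}F|\le2Q^{-1/2}\,\mathrm{sd}_{\tilde P_0}(F).
$$
Together with (13), this proves (9).

(ii) Suppose that $\mathcal A$ has advantage at least $\delta>0$ for infinitely many $b$. By (8), $\tilde P_i$ and $P_i$ are within $\epsilon_b$ in total variation. Hence Algorithm 1 followed by $\mathcal A$ has advantage at least $\delta-o(1)$.

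Each data entry is an affine function of the rational vectors (3), with coefficients determined in step (a). Storing these coefficients to sufficiently many bits, still $p^{O(1)}$, reproduces the rounded data unless an entry lies within a $2^{-p}$ fraction of a rounding cell from its boundary. This exception has probability $o(1)$ by (8), because under $P_i$ each entry is conditionally Gaussian with variance at least one.

By averaging, we can fix the draws in step (a) and the random bits of $\mathcal A$ while keeping advantage at least $\delta/2$. This fixes an admissible template. The rest of the computation is a circuit of size $p^{O(1)}\le2^{O(b^3)}$ acting on the tables, contrary to Conjecture 1. ∎

### A.7 Proof of Theorem 3

For $c=12C+4$ we have $d^C=o(n)$. By Lemma 4(iii), an algorithm for task (i), applied to the first $d^C$ rows, distinguishes $P_0$ from $P_1$ with advantage at least $1/3$. This contradicts Theorem 2(ii).

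For task (ii), run the algorithm on the first $d^C$ rows and remove vertex 1 from its output. If the output has more than $d^C$ vertices, declare the model detached. Otherwise, regress $\mathbf X_1$ on the selected features using the remaining $n'=n-d^C$ rows. Declare the model attached if the residual sum of squares is at most $2n'$.

Under $P_1$, the selected set contains $\xi_1$ with probability at least $2/3$. The residual sum of squares is then bounded by a $\chi^2_{n'}$ variable. Under $P_0$, it is $kr+1$ times a chi-squared variable with at least $n'/2$ degrees of freedom. The test has advantage at least $2/3-o(1)$, which again contradicts Theorem 2(ii).

The final assertion follows because $\log p\le d$. ∎

### A.8 Proof of Theorem 4

Every attached model has $\beta_1=0$. A level-$\alpha$ test therefore rejects with probability at most $\alpha$ under $P_1$. By Theorem 2(ii), it rejects with probability at most $\alpha+o(1)$ under $P_0$, and hence under some detached model. This proves (i).

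A valid interval contains zero with probability at least $1-\alpha$ under $P_1$, and so with probability at least $1-\alpha-o(1)$ under $P_0$. Under $P_0$ it also contains $kr/(kr+1)\ge1/2$ with probability at least $1-\alpha$. It thus contains both points with probability at least $1-2\alpha-o(1)$ under $P_0$, and hence under some detached model. This proves (ii). ∎

## References

Bandeira, A. S., El Alaoui, A., Hopkins, S. B., Schramm, T., Wein, A. S. and Zadik, I. (2022). The Franz–Parisi criterion and computational trade-offs in high dimensional statistics. *NeurIPS*.

Beaver, D. and Feigenbaum, J. (1990). Hiding instances in multioracle queries. *STACS*.

Bhaskara, A., Charikar, M., Chlamtáč, E., Feige, U. and Vijayaraghavan, A. (2010). Detecting high log-densities: an $O(n^{1/4})$ approximation for densest $k$-subgraph. *STOC*.

Black, J., Rogaway, P. and Shrimpton, T. (2002). Encryption-scheme security in the presence of key-dependent messages. *Selected Areas in Cryptography*.

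Buhai, R.-D., Ding, J. and Tiegel, S. (2024). Computational-statistical gaps for improper learning in sparse linear regression. arXiv:2402.14103.

Cai, T. T. and Guo, Z. (2017). Confidence intervals for high-dimensional linear regression: minimax rates and adaptivity. *Annals of Statistics*, 45.

Chlamtáč, E., Manurangsi, P., Moshkovitz, D. and Vijayaraghavan, A. (2017). Approximation algorithms for label cover and the log-density threshold. *SODA*.

Chor, B., Goldreich, O., Kushilevitz, E. and Sudan, M. (1998). Private information retrieval. *Journal of the ACM*, 45.

Gupte, A., Vafa, N. and Vaikuntanathan, V. (2024). Sparse linear regression and lattice problems. *Theory of Cryptography Conference*.

Holmgren, J. and Wein, A. S. (2021). Counterexamples to the low-degree conjecture. *ITCS*.

Hopkins, S. B. (2018). *Statistical Inference and the Sum of Squares Method*. PhD thesis, Cornell University.

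Javanmard, A. and Montanari, A. (2014). Confidence intervals and hypothesis testing for high-dimensional regression. *Journal of Machine Learning Research*, 15.

Kelner, J., Koehler, F., Meka, R. and Moitra, A. (2020). Learning some popular Gaussian graphical models without condition number bounds. *NeurIPS*.

Kelner, J., Koehler, F., Meka, R. and Rohatgi, D. (2024). Lasso with latents: efficient estimation, covariate rescaling, and computational-statistical gaps. arXiv:2402.15409.

Kunisky, D., Wein, A. S. and Bandeira, A. S. (2022). Notes on computational hardness of hypothesis testing: predictions using the low-degree likelihood ratio. In *Mathematical Analysis, its Applications and Computation*. Springer.

Liang, F., Xue, J. and Jia, B. (2020). Markov neighborhood regression for high-dimensional inference. arXiv:2010.08864.

Meinshausen, N. and Bühlmann, P. (2006). High-dimensional graphs and variable selection with the Lasso. *Annals of Statistics*, 34.

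Misra, S., Vuffray, M. and Lokhov, A. Y. (2020). Information theoretic optimal learning of Gaussian graphical models. *COLT*.

Shen, E., Wu, T., Majid, M. and Moitra, A. (2026). Learning Gaussian graphical models from a Glauber trajectory without mixing. arXiv:2606.31230.

van de Geer, S., Bühlmann, P., Ritov, Y. and Dezeure, R. (2014). On asymptotically optimal confidence regions and tests for high-dimensional models. *Annals of Statistics*, 42.

Xie, J. and Huang, D. (2026). Linear functional testing with general loadings in sparse regression: separation rates and computational barriers. arXiv:2605.21360.

Zhang, C.-H. and Zhang, S. S. (2014). Confidence intervals for low dimensional parameters in high dimensional linear models. *Journal of the Royal Statistical Society, Series B*, 76.

Zhang, Y., Wainwright, M. J. and Jordan, M. I. (2014). Lower bounds on the performance of polynomial-time algorithms for sparse linear regression. *COLT*.
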